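\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}


\title[Central characters and admissibility]
{Central characters and admissibility for modular representations of reductive $p$-adic groups}
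\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the connected reductive groups over a local field of residue characteristic $p$ whose smooth irreducible $\Fpbar$-linear representations are all admissible, and those whose smooth irreducible $\Fpbar$-linear representations all have a central character.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, let $\bG$ be a connected reductive group over $F$, and let $G=\bG(F)$. Let $E$ be an algebraically closed field of characteristic $p$. A smooth $E$-linear representation of $G$ is admissible if the vectors fixed by any open subgroup form a finite-dimensional space. It has a central character if the center of $G$ acts through $E^\times$. Berger proved in \cite{Ber} that the smooth irreducible $\Fpbar$-linear representations of $\GL_2(\Qp)$ have a central character, so that they are admissible by the work of Barthel-Livn\'e \cite{BL94,BL95} and Breuil \cite{Bre}. Abe, Henniart, Herzig and Vign\'eras then asked whether smooth irreducible representations have these two properties for every $G$ (questions 1 and 2 of \cite{AHHV}).

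Non-admissible irreducible representations of $\GL_2(F)$ were constructed by Le \cite{Le19}, Ghate-Sheth \cite{GS} and Ghate-Le-Sheth \cite{GLS} for $p>3$ and residue fields other than $\Fp$, and by Huang \cite{Hua} for $p>3$ and $F \neq \Qp$ totally ramified over $\Qp$. Le \cite{Le24} found examples with no central character. Le and Singh \cite{LS} obtained both kinds of examples for $\GL_n(F)$, when $n \geq 2$, $p>7$ and $F \neq \Qp$. Under these hypotheses on $p$ and $F$, Kozio\l{} \cite{Koz} deduced that every split group which is not a torus has a non-admissible irreducible representation. All these constructions start from $\GL_2(F)$ with $F \neq \Qp$. They leave open the split groups over $\Qp$, beginning with $\GL_3(\Qp)$, as well as non-split groups and small primes.

In this paper, we answer both questions for all $\bG$, $F$ and $p$. Call $\bG$ \emph{elementary} if $\bG^{\ad}$ is anisotropic, or if $F=\Qp$ and every isotropic $F$-simple factor of $\bG^{\ad}$ is isomorphic to $\PGL_2$.

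\begin{enonce*}{Theorem A}
The smooth irreducible $E$-linear representations of $G$ are all admissible if and only if $\bG$ is elementary.
\end{enonce*}

\begin{enonce*}{Theorem B}
The group $G$ has a smooth irreducible $E$-linear representation with no central character if and only if $\bG$ is not elementary, the center of $G$ is not compact, and $E$ is countable.
\end{enonce*}

For example, if $D$ is a central division algebra over $F$ and $n \geq 2$, then the analogue of Berger's theorem for $\GL_n(D)$ holds only when $n=2$ and $D=\Qp$. The existence statements in theorems A and B remain true when $E$ is not algebraically closed. Unlike \cite{LS}, we do not prescribe the endomorphism algebras of our representations, and we do not decide in general whether Schur's lemma can fail when the center of $G$ is compact.

Here is an outline of the proof. Elementary groups are handled by induction on the number of factors $\PGL_2$. For the other groups, parabolic induction reduces us to groups of rank one and to split groups of rank two over $\Qp$. We show that for these, some compact induction $\cL$ of a weight has $\cL \oplus \cL$ as a subquotient. By gluing such copies back onto $\cL$, we can make the group algebra act on a space of invariants through any given sequence of linear operators. Matrix units then give theorem A, and the elements of $E(X)$ give theorem B. In order to find the copies, we embed $\cL$ in a universal principal series $\Pi$, and we compare the cohomology of a compact unipotent group with coefficients in $\cL$ and in $\Pi$. Classes of degree one which die in $\Pi$ give rise to compact inductions inside $\Pi/\cL$.

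Several ingredients come from earlier work. The Hecke action on cohomology is Emerton's \cite{Eme}, and we compute it for principal series as Hauseux does in \cite{Hau}. The comparison of compact and parabolic inductions goes back to \cite{BL94} and \cite{Her}. For $\GL_2(F)$, new weights in quotients of compact inductions were studied by Hendel \cite{Hen}, among others. The idea of encoding linear operators in the gluing data of a representation is due to Le \cite{Le19}, in the setting of diagrams, and parabolic induction is used to change the group in \cite{GLS} and \cite{Koz}.

\section{Elementary groups}
\label{elem}

Let $G_1=\GL_2(\Qp)/p^{\ZZ}$, let $\sigma$ be a smooth irreducible $E$-linear representation of $\GL_2(\Zp)$, and let $V=\ind_{\GL_2(\Zp)}^{G_1} \sigma$. We start by recalling the structure of $V$.

\begin{theo}\label{blb}
\begin{enumerate}
\item We have $\End_{G_1}(V)=E[T]$, and $V$ is a free $E[T]$-module.
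\item Every nonzero subrepresentation of $V$ contains $Q(T)V$ for some $Q \neq 0$.
\item If $\lambda \in E$, then $V/(T-\lambda)V$ is admissible and of finite length.
\end{enumerate}
\end{theo}

The case $\lambda=0$ of (3) is proved in \cite{Bre}, and the rest in \cite{BL94,BL95}. Item (2) follows from the fact, used there to produce Hecke eigenvalues, that a nonzero Hecke submodule of the pro-$p$ Iwahori invariants of $V$ has finite codimension.

\begin{prop}\label{prod}
Let $C$ be a locally profinite group which has a finitely generated, discrete and cocompact central subgroup. If $n \geq 0$, then every smooth irreducible $E$-linear representation $\pi$ of $G_1^n \times C$ is admissible.
\end{prop}

\begin{proof}
We use induction on $n$, for all $C$ at once. If $n=0$, and if $\Lambda$ is the given central subgroup, then $\pi$ is a finitely generated $E[\Lambda]$-module. Hence $\mathfrak{m}\pi \neq \pi$ for some maximal ideal $\mathfrak{m}$, so that $\mathfrak{m}\pi=0$ and $\pi$ is finite-dimensional.

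If $n \geq 1$, write the group as $G_1 \times G_2$, and choose $\sigma$ such that $M=\Hom_{G_1}(V,\pi)$ is nonzero. The space $M$ is an $E[T]$-module with a commuting smooth action of $G_2$. If $T$ has an eigenvector in $M$, then by (3), $\pi$ contains an admissible irreducible representation $\pi_1$ of $G_1$. Since $\End_{G_1}(\pi_1)=E$, we have $\pi=\pi_1 \otimes \pi_2$, where $\pi_2$ is a smooth irreducible representation of $G_2$, and we are done by induction.

Otherwise $M$ is torsion-free. We claim that $V \otimes_{E[T]} M \to \pi$ is injective. If not, its kernel meets $V \otimes_{E[T]} M_0 \simeq V^r$ for some finitely generated submodule $M_0$ of $M$. By (2) and induction on $r$, every nonzero subrepresentation of $V^r$ contains a copy of $V$. By (1), the kernel therefore contains $V \otimes m$ for some $m \neq 0$ in $M_0$, which is absurd. Hence $\pi = V \otimes_{E[T]} M$, and $M$ is a simple $E[T][G_2]$-module because $V$ is free. In particular $T$ is bijective on $M$, and $M$ is a smooth irreducible representation of $G_2 \times \ZZ$. It is admissible by induction, so that $T$ has an eigenvector, a contradiction.
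\end{proof}

Fix a uniformizer $\varpi$ of $F$. We denote by $\Lambda_G$ the group of values at $\varpi$ of the cocharacters of the maximal split central torus of $\bG$. It is a discrete cocompact subgroup of the center of $G$.

\begin{coro}\label{adm}
If $\bG$ is elementary, then every smooth irreducible $E$-linear representation of $G$ is admissible.
\end{coro}

\begin{proof}
If $\bG^{\ad}$ is anisotropic, then $G/\Lambda_G$ is compact and proposition \ref{prod} applies with $n=0$. Otherwise $F=\Qp$. By Clifford theory, the property to be proved holds for a group if and only if it holds for an open normal subgroup of finite index. The group $G$ has such a subgroup which is a quotient of $\SL_2(\Qp)^n \times C$, where $C$ is the product of a compact group and of the points of a torus. A smooth irreducible representation of $\SL_2(\Qp)^n \times C$ extends to $(\Zp^\times \SL_2(\Qp))^n \times C$, with the scalar matrices acting by characters. This last group is open, normal and of finite index in $G_1^n \times C$, so proposition \ref{prod} applies again.
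\end{proof}

\section{Wild groups}
\label{wild}

If $V$ and $V'$ are two representations of a group, we write $V \succeq V'$ when $V'$ is isomorphic to a subquotient of $V$. This relation is transitive and compatible with direct sums.

\begin{defi}
A locally profinite group $\Gamma$ is \emph{wild} if there is a finite field $k$ of characteristic $p$ with the following property. For every field $k' \supset k$, every $k'$-vector space $L$ and every sequence $(a_n)_{n \geq 1}$ of endomorphisms of $L$, there exist a smooth $k'$-linear representation $\pi$ of $\Gamma$, an open subgroup $U$ and an injective $k'$-linear map $\iota : L \to \pi^U$, such that $\iota(a_n l) \in k[\Gamma] \cdot \iota(l)$ for all $n \geq 1$ and $l \in L$.
\end{defi}

A group which has a wild open subgroup, or a wild quotient, is wild, by compact induction and by inflation respectively.

\begin{prop}\label{glue}
Let $k$ be a finite field of characteristic $p$, and let $P$ be a smooth $k$-linear representation of $\Gamma$, generated by a vector $v \neq 0$. Suppose that any two nonzero subrepresentations of $P$ have nonzero intersection, and that every nonzero endomorphism of $P$ is injective. If $P \succeq P \oplus P$, then $\Gamma$ is wild.
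\end{prop}

\begin{proof}
Apply the hypothesis $P \succeq P \oplus P$ repeatedly to the second summand, and divide $P$ by the union of the successive kernels. We get a subrepresentation $P'$ of $P$ and a surjection $(q_n)_{n \geq 1} : P' \to \bigoplus_{n \geq 1} P$. Its kernel $P''$ is nonzero, since $P$ does not contain $P \oplus P$. If $\xi : P \to P'$ is $\Gamma$-equivariant, then $q_n \xi$ is not injective, because the image of an injective $\xi$ meets $P''$. Therefore $q_n \xi=0$ for all such $\xi$ and all $n$. In particular, $P' \neq P$.

Given $L$ and $(a_n)$, let $\pi$ be the cokernel of the map
\[ d : L \otimes_k P' \to L \otimes_k P, \qquad d(l \otimes x) = l \otimes x - \sum_{n \geq 1} a_n l \otimes q_n(x), \]
and let $\iota(l)$ be the class of $l \otimes v$. It is fixed by the stabilizer of $v$. Choose $g_n \in k[\Gamma]$ such that $g_n v \in P'$, $q_n(g_n v)=v$ and $q_m(g_n v)=0$ for $m \neq n$. We then have $g_n \iota(l)=\iota(a_n l)$.

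It remains to see that $\iota$ is injective. The map $d$ is the identity on $L \otimes P''$, and this subspace meets every nonzero subrepresentation of $L \otimes P'$, so $d$ is injective. If $\iota(l)=0$, then $l \otimes P$ lies in the image of $d$, and there is a $\Gamma$-equivariant map $\xi : P \to L \otimes P'$ with $d\xi(x)=l \otimes x$. The coordinates of $\xi$ in a $k$-basis of $L$ are killed by all the $q_n$, so that $d\xi=\xi$. Hence $l \otimes P \subset L \otimes P'$, and $l=0$.
\end{proof}

\begin{prop}\label{levi}
If $M$ is a Levi subgroup of $G$ and $M/\Lambda_M$ is wild, then $G/\Lambda_G$ is wild.
\end{prop}

\begin{proof}
Let $Q=MN$ and $\overline{Q}=M\overline{N}$ be opposite parabolic subgroups. Given $L$ and $(a_n)$, let $\pi$, $U$ and $\iota$ be as in the definition for $M/\Lambda_M$. The group $\Lambda_G$ acts trivially on $\Ind_{\overline{Q}}^G \pi$. If $C$ is a compact open subgroup of $N$ and $x \in \pi$, let $[C,x]$ be the function with support in $\overline{Q}C$ which equals $x$ on $C$. We have $m[C,x]=[mCm^{-1},mx]$ for $m \in M$. Some element of $\Lambda_M$ strictly contracts $N$, and it acts trivially on $\pi$. By applying a power of it and summing $N$-translates, we see that $k[Q] \cdot [C,x]$ contains $[C,mx]$ for all $m \in M$.

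Let $U'$ be a compact open subgroup of $G$ with an Iwahori decomposition, such that $U' \cap M$ maps into $U$. The map $l \mapsto [U' \cap N,\iota(l)]$ takes values in the $U'$-invariants, and it has the required properties.
\end{proof}

In the next proposition, $E$ can be any field of characteristic $p$.

\begin{prop}\label{conseq}
If $G/\Lambda_G$ is wild, then $G$ has a smooth irreducible $E$-linear representation which is not admissible. If in addition $E$ is countable and $\Lambda_G \neq 1$, then $G$ has one with no central character.
\end{prop}

\begin{proof}
Let $E'$ be a finite extension of $E$ containing $k$. First take $L=\bigoplus_{i \geq 1} E'$, and let $(a_n)$ run through the matrix units. The $E'[G]$-module generated by $\iota(L)$ is generated by any nonzero vector of $\iota(L)$. It thus has an irreducible quotient $\pi_1$, and $L$ injects into $\pi_1^U$. The $E[G]$-module $\pi_1$ is finitely generated, so it has an irreducible quotient $q : \pi_1 \to \pi_2$. If $c_1,\hdots,c_r$ is a basis of $E'/E$, then the kernel of $(qc_1,\hdots,qc_r) : \pi_1 \to \pi_2^r$ is stable under $E'$, hence zero. Therefore $\pi_2$ is not admissible.

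If $E$ is countable, take $k'=L=E'(X)$, and let $(a_n)$ run through the elements of $k'$. The module $\pi_1=k[G] \cdot \iota(1)$ is then a nonzero $k'$-vector space. Choose $z \in \Lambda_G$ and a homomorphism $\nu : G \to \ZZ$ with open kernel, such that $m=\nu(z)>0$. Let $\pi_2$ be the twist of $\pi_1$ by $X^\nu$, so that $z$ acts on $\pi_2$ by $X^m$. The $k[G]$-submodule of $\pi_2$ generated by the $X^i\iota(1)$ with $0 \leq i<m$ is stable under $X^{\pm 1}$, and hence under the untwisted action of $G$. It is therefore equal to $\pi_2$, and the $E[G]$-module $\pi_2$ has an irreducible quotient. For every $\lambda \in E$, the map $z-\lambda$ is surjective on $\pi_2$, so $z$ does not act by a scalar on this quotient.
\end{proof}

\section{Universal principal series}
\label{ups}

In \S\S \ref{ups}--\ref{rk2}, we assume that we are in one of the following two cases:
\begin{itemize}
\item[(I)] $\bG$ has semisimple $F$-rank one;
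\item[(II)] $F=\Qp$, and $\bG$ is split and simply connected, of type $A_2$, $B_2$ or $G_2$.
\end{itemize}
Let $\Gamma$ be the subgroup of $G$ generated by the parahoric subgroups, so that $\Gamma=G$ in case (II). Let $S$ be a maximal split torus, let $Z$ be its centralizer in $\Gamma$, let $W$ be the Weyl group, and let $B=ZN$ and $\overline{B}=Z\overline{N}$ be the intersections with $\Gamma$ of two opposite minimal parabolic subgroups. Let $K$ be a special parahoric subgroup attached to a vertex of the apartment of $S$, and let $K_1$ be its pro-$p$ radical. The subscripts $0$ and $1$ on $Z$, $N$ and $\overline{N}$ denote intersection with $K$ and with $K_1$.

We use the following standard facts (see \cite{HV} and \cite{Vig}). We have $\Gamma=BK=\overline{B}K$ and $B \cap K=Z_0N_0$. The group $K/K_1$ is a finite reductive group, and $\overline{I}=N_1Z_0\overline{N}_0$ is the inverse image of a Borel subgroup. The group $Z_0$ is normal in $Z$, and $Z_0/Z_1$ is abelian of order prime to $p$. In case (I), $Z/Z_0$ is infinite cyclic, and we choose a subgroup $\Lambda$ of $S \cap \Gamma$ which maps isomorphically onto a subgroup of finite index of $Z/Z_0$. In case (II), $\Lambda$ is the group of values at $p$ of the cocharacters of $S$, so that $Z=Z_0 \times \Lambda$.

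All representations are smooth and $k$-linear, where $k$ is a finite field which splits $Z_0/Z_1$. A \emph{character} means a smooth character $Z_0 \to k^\times$. There are finitely many of them.

Write ${}^zN_0=zN_0z^{-1}$. Let $Z^+$ be the monoid of those $z \in Z$ with ${}^zN_0 \subset N_0$, and let $\Lambda^+=\Lambda \cap Z^+$. We say that a property holds for large $t$ if it holds on a translate of $\Lambda^+$. If $V$ is a representation of $N_0Z^+$, then $Z^+$ acts on $\rH^j(N_0,V)$ by the Hecke operators (\S 3 of \cite{Eme})
\[ h_z : \rH^j(N_0,V) \xrightarrow{\ z\ } \rH^j({}^zN_0,V) \xrightarrow{\ \mathrm{cor}\ } \rH^j(N_0,V). \]
Let $\kappa$ be the fraction field of $k[\Lambda]$, and let
\[ \cH^j(V) = \rH^j(N_0,V) \otimes_{k[\Lambda^+]} \kappa. \]
The $\cH^j$ form a cohomological $\delta$-functor which commutes with filtered unions. They take values in the smooth $\kappa$-linear representations of $Z$ on which $\Lambda$ acts tautologically. We call these \emph{modules}. Note that if $V^+ \subset V$ is stable under $N_0Z^+$, and if each vector of $V$ is moved into $V^+$ by all large $t$, then $\cH^j(V^+)=\cH^j(V)$. Indeed, a cochain with values in $V/V^+$ takes finitely many values, so it is killed by $h_t$ for large $t$.

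If $\chi$ is a character, let $e$ be the standard generator of $\ind_{Z_0}^Z \chi$, and let
\[ R_\chi = \End_Z(\ind_{Z_0}^Z \chi), \qquad \tau_\chi = (\ind_{Z_0}^Z \chi) \otimes_{k[\Lambda]} \kappa. \]
In both cases, $\chi$ extends to its stabilizer $Z_\chi$ in $Z$. Hence $R_\chi \simeq k[Z_\chi/Z_0]$ is a domain, finite over $k[\Lambda]$, and $\ind_{Z_0}^Z \chi$ is free over $R_\chi$. The $\chi$-eigenspace of $\tau_\chi$ is the fraction field of $R_\chi$, so $\tau_\chi$ is a simple module. Every nonzero module has a $Z_0$-eigenvector, and therefore contains some $\tau_\chi$.

\begin{lemm}\label{cind}
If $C$ is a finite-dimensional representation of $K$, and $V=\ind_K^\Gamma C$, then
\[ \cH^j(V) = \left( \ind_{Z_0}^Z \rH^j(N_0,C) \right) \otimes_{k[\Lambda]} \kappa. \]
Every nonzero subrepresentation of $V$ has nonzero $\cH^0$. In particular, a $\Gamma$-equivariant map out of $V$ is injective if it is injective on $\cH^0$.
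\end{lemm}

\begin{proof}
Since $\Gamma=BK$, we have $V=\ind_{Z_0N_0}^B C$. The subspace $V^+$ spanned by $N_0Z^+ \cdot C$ absorbs every vector under large $t$, and it is the direct sum over $z \in Z^+/Z_0$ of the representations $\ind_{{}^zN_0}^{N_0} zC$. By Shapiro's lemma, $\rH^j(N_0,V^+)=k[Z^+] \otimes_{k[Z_0]} \rH^j(N_0,C)$. This gives the formula, and shows that $(V^+)^{N_0}$ is torsion-free over $k[\Lambda^+]$. A nonzero subrepresentation of $V$ meets $V^+$, and hence $(V^+)^{N_0}$ because $N_0$ is pro-$p$.
\end{proof}

The universal principal series is $\Pi_\chi=\Ind_{\overline{B}}^\Gamma (\ind_{Z_0}^Z \chi)$, where $\Gamma$ acts by right translations. An element $u$ of $R_\chi$ acts on the values of functions. We denote this endomorphism of $\Pi_\chi$ by $f \mapsto u * f$. It is injective if $u \neq 0$. Let $\phi_\chi$ be the function with support $\overline{B}N_0$ which equals $e$ on $N_0$. We have $h_t \phi_\chi=t * \phi_\chi$ for $t \in \Lambda^+$.

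The Bruhat decomposition gives a $B$-stable filtration of $\Pi_\chi$. Its graded pieces are the spaces $\Pi_\chi(w)$ of functions on $\overline{B}wN$ with compact support modulo $\overline{B}$, for $w \in W$, and $\Pi_\chi(1)$ is a subspace of $\Pi_\chi$. Let $N_w=N \cap w^{-1}\overline{N}w$, and let $(\ind_{Z_0}^Z \chi)^w$ be the representation on which $z$ acts as $wzw^{-1}$.

\begin{lemm}\label{cell}
We have
\[ \cH^j(\Pi_\chi(w)) = \left( \rH^j(N_w \cap N_0,k) \otimes_k (\ind_{Z_0}^Z \chi)^w \right) \otimes_{k[\Lambda^+]} \kappa, \]
where $Z^+$ acts on the first factor by the Hecke operators of $N_w \cap N_0$. In particular, $\cH^0(\Pi_\chi) \simeq \tau_\chi$ is generated by $\phi_\chi$.
\end{lemm}

\begin{proof}
The functions with support in $\overline{B}wN_0$ absorb every vector under large $t$, and they form the representation of $N_0$ induced from the trivial action of $N_w \cap N_0$ on $(\ind_{Z_0}^Z \chi)^w$. The formula is then Shapiro's lemma, whose isomorphism is given by restricting to $N_w \cap N_0$ and evaluating at $w$. It is compatible with $h_z$: in the double coset formula for the restriction of a corestriction from ${}^zN_0$, only the trivial double coset contributes to the value at $w$. If $w \neq 1$ and $t$ is large, then $h_t$ acts on $\rH^0(N_w \cap N_0,k)$ by an index divisible by $p$. This implies the last assertion.
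\end{proof}

We view $\Ind_{\overline{I}}^K \chi$ as a $K$-stable subspace of $\Pi_\chi$, by sending $f$ to the function $bg \mapsto f(g) \, be$, where $b \in \overline{B}$ and $g \in K$. This subspace contains $\phi_\chi$. By \S 7 of \cite{CL}, the representation $\sigma_\chi$ of $K$ generated by $\phi_\chi$ is absolutely irreducible. Its $N_0$-invariants and its $\overline{N}_0$-coinvariants are lines on which $Z_0$ acts by $\chi$. Let
\[ \cL_\chi = \ind_K^\Gamma \sigma_\chi. \]
By lemmas \ref{cind} and \ref{cell}, the natural map $\cL_\chi \to \Pi_\chi$ is an isomorphism on $\cH^0$. It is therefore injective, and we identify $\cL_\chi$ with its image.

\begin{lemm}\label{weight}
Let $V$ be a representation of $\Gamma$, and let $v \in V^{N_0}$ be an eigenvector for $Z_0$ with character $\chi$. For large $t$, there is a map $\cL_\chi \to V$ which sends $\phi_\chi$ to $h_t v$.
\end{lemm}

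\begin{proof}
For large $t$, we have ${}^tN_0 \subset N_1$, and $tv$ is fixed by $\overline{N}_0$. The vector $tv$ is then a $\chi$-eigenvector for $\overline{I} \cap tKt^{-1}={}^tN_0 Z_0 \overline{N}_0$, so that $y=\sum_{n \in N_1/{}^tN_0} ntv$ is a $\chi$-eigenvector for $\overline{I}$. The corresponding map $\Ind_{\overline{I}}^K \chi \to V$ sends $\phi_\chi$ to $\sum_{n \in N_0/N_1} ny=h_tv$. We restrict it to $\sigma_\chi$ and use Frobenius reciprocity.
\end{proof}

\begin{prop}\label{latt}
\begin{enumerate}
\item If $V$ is a representation of $\Gamma$ and $\cH^0(V)$ contains $\bigoplus_{i=1}^r \tau_{\chi_i}$, then $V$ contains $\bigoplus_{i=1}^r \cL_{\chi_i}$.
\item The space $\Pi_\chi$ is the directed union of the $t^{-1} * \cL_\chi$ for $t \in \Lambda^+$. Hence every finitely generated subrepresentation (resp.\ subquotient) of $\Pi_\chi$ is isomorphic to a subrepresentation (resp.\ subquotient) of $\cL_\chi$.
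\item Every map $\cL_\chi \to \Pi_\chi$ is given by an element of $R_\chi$.
\item If $\cM$ is a nonzero subrepresentation of $\Pi_\chi$, then $\cH^0(\cM)=\cH^0(\Pi_\chi)$, and $\cM$ contains $u * \cL_\chi$ for some nonzero $u \in R_\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) After clearing denominators, the generator of $\tau_{\chi_i}$ comes from some $v_i \in V^{N_0}$. The vectors $(z-\chi_i(z))v_i$ with $z \in Z_0$ are finite in number, and torsion over $k[\Lambda^+]$. We may thus multiply $v_i$ by a nonzero element of $k[\Lambda^+]$, so as to make it a $\chi_i$-eigenvector. Lemma \ref{weight} gives a map $\bigoplus_i \cL_{\chi_i} \to V$ which is injective on $\cH^0$, and therefore injective by lemma \ref{cind}.

(2) We have $t * \cL_\chi \subset \cL_\chi$ because $t * \phi_\chi=h_t\phi_\chi$, so the union is directed. For $n \in N$, $z \in Z$ and $t \in \Lambda^+$, it contains $t^{-1} * (ntz\phi_\chi)$, whose restriction to $N$ is $ze$ times the characteristic function of ${}^{tz}N_0 \, n^{-1}$. These functions span $\Pi_\chi(1)$, and the translates of $\Pi_\chi(1)$ span $\Pi_\chi$.

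(3) We have $\Hom_K(\sigma_\chi,\Pi_\chi)=\Hom_{Z_0}((\sigma_\chi)_{\overline{N}_0},\ind_{Z_0}^Z \chi)=R_\chi$.

(4) By (2) and lemma \ref{cind}, $\cH^0(\cM)$ is a nonzero submodule of the simple module $\cH^0(\Pi_\chi)$. Now apply (1) and (3).
\end{proof}

By (4), two nonzero subrepresentations of $\cL_\chi$ cannot have zero intersection. By (3), its nonzero endomorphisms are injective. Proposition \ref{glue} therefore applies to $\cL_\chi$ as soon as $\cL_\chi \succeq \cL_\chi \oplus \cL_\chi$.

We call \emph{lattice} a nonzero subrepresentation of $\Pi_\chi$ which is isomorphic to $\ind_K^\Gamma C$ for some finite-dimensional $C$. We write $\chi \to \psi$ if there is a lattice $\cM$ in $\Pi_\chi$ such that $\cH^0(\Pi_\chi/\cM)$ contains $\tau_\psi$. By (1) and (2), this implies that $\cL_\chi \succeq \cL_\psi$. The next lemma allows us to turn extensions into direct sums.

\begin{lemm}\label{split}
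Suppose that for every character $\psi$, there is a character $\psi'$ with $\psi \to \psi'$. If $V$ is a quotient of $\Pi_\chi$ such that $\cH^0(V)$ has length at least $2$, then $\cL_\chi \succeq \cL_{\chi_1} \oplus \cL_{\chi_2}$ for some $\chi_1$ and $\chi_2$.
\end{lemm}

\begin{proof}
By proposition \ref{latt}, $V$ contains some $\cL_\psi$. By the hypothesis and item (2) of that proposition, $\cL_\psi$ has a nonzero subrepresentation $\cM$ such that $\cH^0(\cL_\psi/\cM) \neq 0$. We have $\cH^0(\cM)=\cH^0(\cL_\psi)$ by (4). The image of $\cH^0(V)$ in $\cH^0(V/\cM)$ is thus $\cH^0(V)/\cH^0(\cL_\psi)$. It is nonzero, and it injects into $\cH^0(V/\cL_\psi)$. On the other hand, the submodule $\cH^0(\cL_\psi/\cM)$ of $\cH^0(V/\cM)$ maps to zero in $\cH^0(V/\cL_\psi)$. Hence $\cH^0(V/\cM)$ contains a direct sum of two nonzero modules, and we conclude by (1) and (2).
\end{proof}

\section{Groups of rank one}
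\label{rk1}

In this section, we are in case (I), and we assume that $F \neq \Qp$ or that $N$ has dimension at least $2$ over $F$. This assumption is used through the following lemma.

\begin{lemm}\label{transfer}
There exist open subgroups $J' \subset J$ of $N_1$, such that $\dim \rH^1(J,k) \geq 2$ and the corestriction $\rH^1(J',k) \to \rH^1(J,k)$ is zero.
\end{lemm}

\begin{proof}
Let $J''$ denote the Frattini subgroup of $J'$. We first find compact open subgroups $J' \subset J$ of $N$ such that $[J,J'] \subset J''$, and such that $J/J'$ is elementary abelian of order at least $p^2$. If $F$ has characteristic $0$, then $N$ is a $p$-adic analytic group of dimension at least $2$. We take for $J$ a uniform open subgroup (see \cite{DDMS}), and $J'=J^p$. If $F$ has characteristic $p$, then the center of $N$ contains a nonzero $F$-vector space. We take any $J'$, and $J=J' \times A$ with $A \simeq (\ZZ/p\ZZ)^2$ central and $A \cap J'=1$. After conjugating by a large $t$, we have $J \subset N_1$.

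The corestriction is dual to the transfer $J \to J'/J''$. Since $J'/J''$ is central in $J/J''$, the transfer is $x \mapsto x^{[J:J']}$. It is trivial, because $x^p \in J'$ and $x^{p^2} \in J''$.
\end{proof}

\begin{prop}\label{len}
For every $\chi$, the module $\cH^0(\Pi_\chi/\cL_\chi)$ has length at least $2$.
\end{prop}

\begin{proof}
For large $t$, the corestriction from ${}^tN_0$ to $N_0$ factors through the one from $J'$ to $J$, so that $h_t=0$ on $\rH^1(N_0,k)$. Lemma \ref{cell} now shows that $\cH^1(\Pi_\chi)=0$. Since $\cH^0(\cL_\chi)=\cH^0(\Pi_\chi)$, we get $\cH^0(\Pi_\chi/\cL_\chi)=\cH^1(\cL_\chi)$. By lemma \ref{cind}, the length of this module is $\dim \rH^1(N_0,\sigma_\chi)$.

Write $\sigma=\sigma_\chi$, and let $\Omega=C^\infty(N_0,k)$ be the injective envelope of the trivial representation of $N_0$. As $\sigma^{N_0}$ is a line, $\sigma$ embeds in $\Omega$, and $(\Omega/\sigma)^{N_0}=\rH^1(N_0,\sigma)$. If this space has dimension at most $1$, then $\Omega/\sigma$ embeds in $\Omega$ as well. The group $J$ acts trivially on $\sigma$, so we have an exact sequence
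\[ 0 \to \sigma \to \Omega^J \to (\Omega/\sigma)^J \to \rH^1(J,k) \otimes \sigma \to 0. \]
The inequality $\dim (\Omega/\sigma)^J \leq \dim \Omega^J<\infty$ then gives $\dim \rH^1(J,k) \leq 1$, contrary to lemma \ref{transfer}.
\end{proof}

\begin{theo}\label{wild1}
The group $\Gamma$ is wild.
\end{theo}

\begin{proof}
There are finitely many characters, so we can choose $\chi$ such that $\cL_\chi \succeq \cL_\psi$ implies $\cL_\psi \succeq \cL_\chi$. By proposition \ref{len}, lemma \ref{split} applies to $\Pi_\chi/\cL_\chi$. We get $\cL_\chi \succeq \cL_{\chi_1} \oplus \cL_{\chi_2} \succeq \cL_\chi \oplus \cL_\chi$, and proposition \ref{glue} applies.
\end{proof}

\section{Split groups of rank two over $\Qp$}
\label{rk2}

We are now in case (II), with $k=\Fp$ and $K=\bG(\Zp)$. Characters are weights modulo $p-1$, and we write them additively. Let $\alpha$ and $\beta$ be the simple roots, with $\alpha$ short, and let $(a,b)$ be the weight whose pairings with $\alpha^\vee$ and $\beta^\vee$ are $a$ and $b$. Let $\rho=(1,1)$, and $w \cdot \lambda=w(\lambda+\rho)-\rho$. The highest short root $\theta_s$ and the highest root $\theta$ are as follows:
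\[ \begin{array}{lll}
A_2 : & \theta_s=\alpha+\beta=(1,1), & \theta=\theta_s; \\
B_2 : & \theta_s=\alpha+\beta=(0,1), & \theta=2\alpha+\beta=(2,0); \\
G_2 : & \theta_s=2\alpha+\beta=(1,0), & \theta=3\alpha+2\beta=(0,1).
\end{array} \]
If $M$ is a module, then $[M]$ denotes the formal sum of its composition factors, and $[\chi]=[\tau_\chi]$. Inequalities between such sums are taken coefficientwise.

\begin{prop}\label{ord}
We have $[\cH^j(\Pi_\chi)]=\sum_{\ell(w)=j} [w \cdot \chi]$. If $\cM$ is a lattice in $\Pi_\chi$ and $j \geq 1$, then there is an exact sequence
\[ 0 \to \cH^{j-1}(\Pi_\chi/\cM) \to \cH^j(\cM) \to \cH^j(\Pi_\chi) \to 0. \]
\end{prop}

\begin{proof}
The group $N_w \cap N_0$ is an iterated extension of $d=\ell(w)$ copies of $\Zp$, so it is a Poincar\'e group of dimension $d$ (\S I.4.5 of \cite{Ser}). Corestriction from an open subgroup in degree $j$ is dual to restriction in degree $d-j$. It is thus bijective if $j=d$, and zero for small enough subgroups if $j<d$. The sum of the roots of $N_w$ is $\rho-w^{-1}\rho$, so $Z_0$ acts on $\rH^d(N_w \cap N_0,k)$ by $w^{-1}\rho-\rho$. By lemma \ref{cell}, $\cH^j(\Pi_\chi(w))$ is zero for $j \neq d$, and is the line $\tau_{w^{-1} \cdot \chi}$ for $j=d$.

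If $u \in \Lambda$, then $f \mapsto u * f$ acts on this line by a nonzero constant times $w^{-1}uw \in \kappa$. These characters of $\Lambda$ are distinct for distinct $w$, so the connecting maps of the Bruhat filtration vanish. This proves the formula, and shows that every nonzero $u \in R_\chi=k[\Lambda]$ acts bijectively on $\cH^j(\Pi_\chi)$. This space is finite-dimensional over $\kappa$, so by (2) of proposition \ref{latt}, it is the image of $\cH^j(t^{-1} * \cL_\chi)$ for some $t$. It is therefore the image of $\cH^j(u * \cL_\chi)$ for every $u \neq 0$. By (4) of that proposition, $\cH^j(\cM) \to \cH^j(\Pi_\chi)$ is surjective for all $j$, and the exact sequence follows.
\end{proof}

\begin{coro}\label{stein}
The module $\cH^0(\Pi_0/\cL_0)$ is the direct sum of the $\tau_{-\gamma}$, where $\gamma$ runs through the positive roots which are not simple. In addition,
\[ [\cH^1(\Pi_0/\cL_0)] \leq \sum_{\{\gamma,\delta\}} [-\gamma-\delta] - [-\alpha-s_\alpha\beta] - [-\beta-s_\beta\alpha], \]
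where the sum is over the unordered pairs of distinct positive roots.
\end{coro}

\begin{proof}
The representation $\sigma_0$ is the Steinberg representation of $\bG(\Fp)$. Its restriction to $Z_0N_0$ is $\Ind_{Z_0N_1}^{Z_0N_0} 1$, so that $\rH^j(N_0,\sigma_0)=\rH^j(N_1,k)$. The Frattini quotient of $N_1$ is the Lie algebra of $N$ over $\Fp$, and hence $\rH^1(N_1,k)$ is the direct sum of the characters $-\gamma$ for $\gamma>0$. The group $N_1$ has a $Z_0$-stable normal series whose quotients are the root groups $p\Zp$. By the Hochschild-Serre spectral sequence, the constituents of $\rH^2(N_1,k)$ are among those of $\bigoplus_{\{\gamma,\delta\}} (-\gamma-\delta)$. It remains to apply lemma \ref{cind} and proposition \ref{ord}.
\end{proof}

We next need to come back from $-\gamma$ to $0$. If $\lambda$ is a dominant weight, let $\nabla(\lambda)$ be the representation of $\bG$ over $\Fp$ which is algebraically induced from the character $\lambda$ of $\overline{B}$, and let $L(\lambda)$ be its socle (\S II.2 of \cite{Jan}).

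\begin{prop}\label{weyl}
Let $\lambda=(a,b)$ with $0 \leq a,b \leq p-1$. If $L(\mu)$ is a composition factor of $\nabla(\lambda)$ and $\mu \neq \lambda$, then $\lambda \to \mu$.
\end{prop}

\begin{proof}
Multiplication by a highest weight vector of $\nabla((p-1)\rho-\lambda)$ gives an $N_0$-equivariant embedding of $\nabla(\lambda)$ in the Steinberg module $\nabla((p-1)\rho)$. Hence $\nabla(\lambda)^{N_0}$ is the line spanned by the highest weight vector. Restricting functions to $\bG(\Fp)$ gives a $K$-equivariant map $\nabla(\lambda) \to \Ind_{\overline{I}}^K \lambda \subset \Pi_\lambda$. The image $f$ of the highest weight vector satisfies $f(1)=e$, and
\[ (h_t f)(1) = t \cdot \sum_{n \in t^{-1}N_0t/N_0} f(n). \]
Since $N \cap \overline{N}K=N_0$, the terms with $n \notin N_0$ are multiples of vectors $ue$ with $u \in \Lambda$ and $u \neq 1$. Therefore $h_tf \neq 0$. For large $t$, lemma \ref{weight} and (3) of proposition \ref{latt} show that $h_tf=u * \phi_\lambda$ with $u \neq 0$, so that $f$ is nonzero in $\cH^0(\Pi_\lambda)$. By lemma \ref{cind}, the map $\ind_K^\Gamma \nabla(\lambda) \to \Pi_\lambda$ is injective.

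Let $C$ be a submodule of $\nabla(\lambda)$ such that $L(\mu) \subset \nabla(\lambda)/C$. It is nonzero because $\mu \neq \lambda$, so $\cM=\ind_K^\Gamma C$ is a lattice. The quotient $\Pi_\lambda/\cM$ contains $\ind_K^\Gamma L(\mu)$, whose $\cH^0$ contains $\tau_\mu$ by lemma \ref{cind}.
\end{proof}

\begin{coro}\label{back}
We have $-\theta_s \to 0$. In type $G_2$, we also have $-\theta \to -\theta_s$.
\end{coro}

\begin{proof}
If $p=2$, then all characters are zero, and this follows from corollary \ref{stein}. Assume that $p$ is odd, and let $\ch(\nu)$ denote the Weyl character of a weight $\nu$, so that $\ch(w \cdot \nu)=(-1)^{\ell(w)}\ch(\nu)$. By Jantzen's sum formula (II.8.19 of \cite{Jan}),
\[ \sum_{\gamma>0} \ \sum_{0<mp<\langle \lambda+\rho,\gamma^\vee \rangle} v_p(mp) \, \ch\bigl( \lambda - (\langle \lambda+\rho,\gamma^\vee \rangle - mp)\gamma \bigr) \]
is a linear combination, with positive coefficients, of the characters of the composition factors of $\nabla(\lambda)/L(\lambda)$. The following table lists the Weyl characters which occur in this sum, in four cases.
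\[ \begin{array}{c|c|c|l}
 & \lambda & \gamma & \text{terms for } m=1,2,\hdots \\ \hline
A_2 & (p-2,p-2) & \alpha+\beta & \ch(0,0) \\ \hline
B_2 & (p-1,p-2) & \alpha+\beta & \ch(p-3,0),\ \ch(p-1,0) \\
 & & 2\alpha+\beta & -\ch(p-3,0) \\ \hline
G_2 & (0,p-2) & \alpha+\beta & \ch(p-3,0),\ \ch(p-2,0) \\
 & & 2\alpha+\beta & 0,\ -\ch(p-3,0) \\
 & & 3\alpha+2\beta & 0 \\ \hline
G_2 & (p-2,p-1) & \alpha+\beta & 0,\ -\ch(0,p-2),\ \ch(2p-3,0) \\
 & & 2\alpha+\beta & \ch(0,p-2),\ -\ch(p-3,0), \\
 & & & \quad -\ch(p-2,0),\ \ch(0,p-1) \\
 & & 3\alpha+\beta & -\ch(2p-3,0) \\
 & & 3\alpha+2\beta & 0,\ \ch(p-2,0)
\end{array} \]
We have $v_p(mp)=1$, except when $p=m=3$. The first three sums are $\ch(0,0)$, $\ch(p-1,0)$ and $\ch(p-2,0)$. The last one is $\ch(0,p-1)-\ch(p-3,0)$, to which $\ch(3,0)-\ch(1,0)$ must be added if $p=3$. The highest weights of the four sums are therefore $\mu=(0,0)$, $(p-1,0)$, $(p-2,0)$ and $(0,p-1)$, and in each case $L(\mu)$ is a composition factor of $\nabla(\lambda)$. Modulo $p-1$, the pair $(\lambda,\mu)$ is $(-\theta,-\theta_s)$ in the third case, and $(-\theta_s,0)$ in the others. We conclude by proposition \ref{weyl}.
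\end{proof}

\begin{theo}\label{wild2}
The quotient of $\Gamma$ by its center is wild.
\end{theo}

\begin{proof}
The center acts trivially on $\cL_0$, so by proposition \ref{glue}, it is enough to prove that $\cL_0 \succeq \cL_0 \oplus \cL_0$. By corollary \ref{back}, we have $\cL_{-\theta_s} \succeq \cL_0$.

In types $B_2$ and $G_2$, corollary \ref{stein} and proposition \ref{latt} give $\cL_0 \succeq \cL_{-\theta_s} \oplus \cL_{-\theta}$. In type $G_2$, we have $\cL_{-\theta} \succeq \cL_{-\theta_s}$ by corollary \ref{back}. In type $B_2$ with $p \leq 3$, the character $-\theta$ is zero. These cases are thus settled.

There remain type $A_2$, and type $B_2$ with $p \geq 5$. For each positive root $\gamma$ which is not simple, choose a lattice $\cM_\gamma$ in $\Pi_{-\gamma}$, in such a way that $\cH^0(\Pi_{-\theta_s}/\cM_{\theta_s})$ contains $\tau_0$. By corollary \ref{stein} and proposition \ref{latt}, we can embed $Y=\bigoplus_\gamma \cM_\gamma$ in $\Pi_0/\cL_0$. If $V$ is the cokernel, then the sequence
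\[ \cH^0(V) \to \cH^1(Y) \to \cH^1(\Pi_0/\cL_0) \]
is exact. Proposition \ref{ord} gives
\[ [\cH^1(Y)] \geq [0] + \sum_\gamma \bigl( [-\alpha-s_\alpha\gamma] + [-\beta-s_\beta\gamma] \bigr), \]
and corollary \ref{stein} bounds the third term. In type $A_2$, we obtain
\[ [\cH^1(Y)] \geq [0]+2[-\theta_s], \qquad [\cH^1(\Pi_0/\cL_0)] \leq [-\theta_s]. \]
In type $B_2$, we obtain
\begin{align*}
[\cH^1(Y)] &\geq [0]+2[-\theta_s]+[-\alpha-\theta_s]+[-\beta-\theta], \\
[\cH^1(\Pi_0/\cL_0)] &\leq [-\theta_s]+[-\alpha-\theta_s]+[-\beta-\theta]+[-\theta-\theta_s],
\end{align*}
and $\theta+\theta_s=(2,1)$ is congruent to neither $0$ nor $\theta_s$ modulo $p-1$, since $p \geq 5$. In both types, it follows that $[\cH^0(V)] \geq [0]+[-\theta_s]$.

If $p$ is odd, then the characters $0$ and $-\theta_s$ are distinct. By decomposing $\cH^0(V)$ under the prime-to-$p$ part of $Z_0$, we see that it contains $\tau_0 \oplus \tau_{-\theta_s}$. Hence $\cL_0 \succeq \cL_0 \oplus \cL_{-\theta_s} \succeq \cL_0 \oplus \cL_0$. If $p=2$, then $0$ is the only character and $0 \to 0$, so that lemma \ref{split} gives $\cL_0 \succeq \cL_0 \oplus \cL_0$.
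\end{proof}

\section{Proof of the theorems}
\label{proofs}

We return to an arbitrary connected reductive group $\bG$ over $F$.

\begin{prop}\label{final}
If $\bG$ is not elementary, then $G/\Lambda_G$ is wild.
\end{prop}

\begin{proof}
By proposition \ref{levi}, it is enough to find a Levi subgroup $M$ such that $M/\Lambda_M$ is wild. Since $\bG^{\ad}$ is isotropic, there is at least one simple relative root. Suppose first that $F \neq \Qp$, or that the root group of some simple relative root has dimension at least $2$. Let $M$ be the Levi subgroup of semisimple rank one attached to such a root. The subgroup of $M$ generated by the parahoric subgroups is wild by theorem \ref{wild1}. It meets $\Lambda_M$ trivially, so it is an open subgroup of $M/\Lambda_M$.

Otherwise $F=\Qp$, and all the relative root groups have dimension one. Let $\bG'$ be an isotropic simple factor of $\bG^{\ad}$. The centralizer of a maximal split torus of $\bG'$ acts on each root group through a character defined over $F$. The root groups generate $\bG'$, whose center is trivial, so this centralizer embeds in a split torus, and $\bG'$ is split. As $\bG$ is not elementary, we can choose $\bG'$ of rank at least $2$. Let $M$ be the Levi subgroup of $G$ attached to two adjacent simple roots of $\bG'$. Its adjoint group has a factor $\mathbf{H}^{\ad}$, where $\mathbf{H}$ is as in case (II). The image of $M$ in $\mathbf{H}^{\ad}(\Qp)$ is a quotient of $M/\Lambda_M$, and it contains the quotient of $\mathbf{H}(\Qp)$ by its center as an open subgroup. It is therefore wild by theorem \ref{wild2}.
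\end{proof}

Theorem A now follows from corollary \ref{adm} and from propositions \ref{conseq} and \ref{final}. The same two propositions show that the three conditions of theorem B are sufficient, since $\Lambda_G \neq 1$ when the center of $G$ is not compact.

For the converse, let $\pi$ be a smooth irreducible $E$-linear representation of $G$. If $\bG$ is elementary, then $\pi$ is admissible, so the center has a common eigenvector in $\pi^U$ for $U$ open and small enough. If the center is compact, then it acts on $\pi$ through a finite quotient, and again has a common eigenvector. In both cases, the corresponding eigenspace is all of $\pi$. Finally, if $E$ is uncountable, then the division algebra $\End_G(\pi)$ has countable dimension over $E$, because $\pi$ does, and hence is equal to $E$. In all three cases $\pi$ has a central character, and theorem B is proved.

\end{document}
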